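\documentclass{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\newcommand{\co}{\operatorname{co}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}

\begin{document}
\title{Sharp stability of the Brunn-Minkowski inequality in the full range of the deficit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A,B\subset\R^n$ with $n\ge2$ and $|A|\le|B|$. Put $t=|A|^{1/n}/(|A|^{1/n}+|B|^{1/n})$ and $\delta=|A+B|/(|A|^{1/n}+|B|^{1/n})^n-1$. We show that whenever $\delta<t^n$, there are homothetic convex sets $K_A\supset A$ and $K_B\supset B$ with
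$\frac{|K_A\setminus A|}{|A|}+\frac{|K_B\setminus B|}{|B|}\le C_n(t^{-1/2}\delta^{1/2}+t^{1-n}\delta)$.
The range of $\delta$ is exactly optimal, and the bound is optimal up to $C_n$ at every point of it. The key ingredients are the sharp linear estimates $|\co(A)\setminus A|\le C_nt^{-1}\delta|A|$ and $|\co(B)\setminus B|\le C_nt^{1-n}\delta|B|$, and a sharp bound on the symmetric difference which holds for all $\delta$.
\end{abstract}

\maketitle

\section{Introduction}
Let $n\ge2$, and let $A,B\subset\R^n$ be measurable with $0<|A|\le|B|<\infty$, where $|\cdot|$ is outer Lebesgue measure. By the Brunn-Minkowski inequality,
$$|A+B|^{1/n}\ge|A|^{1/n}+|B|^{1/n},$$
and equality forces $A$ and $B$ to fill homothetic convex sets up to measure zero. The stability problem for this inequality has two parameters:
\begin{itemize}
\item the \emph{deficit} $\delta:=\dfrac{|A+B|}{(|A|^{1/n}+|B|^{1/n})^n}-1$, and
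\item the \emph{volume ratio} $t:=\dfrac{|A|^{1/n}}{|A|^{1/n}+|B|^{1/n}}\in(0,\frac12]$.
\end{itemize}

\begin{quest}\label{quest}
For given $t$ and $\delta$, how closely can $A$ and $B$ be enclosed in homothetic convex sets?
\end{quest}

Van Hintum, Spink and Tiba \cite{planar} showed in the plane that the relative excess volume is $O(t^{-1/2}\delta^{1/2})$, and Figalli, van Hintum and Tiba \cite{FHT} proved the same in every dimension. Both theorems require $\delta$ to be sufficiently small in terms of $t$. On the other hand, van Hintum and Keevash \cite{HK} showed that the excess is bounded exactly when $\delta<t^n$. Our main result answers Question~\ref{quest} in the whole of that range, up to a dimensional constant.

\begin{thm}\label{main}
There is a constant $C_n$ such that if $\delta<t^n$, then there are homothetic convex sets $K_A\supset A$ and $K_B\supset B$ with
$$\frac{|K_A\setminus A|}{|A|}+\frac{|K_B\setminus B|}{|B|}\le C_n\left(t^{-\frac12}\delta^{\frac12}+t^{1-n}\delta\right).$$
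\end{thm}

For every $t$ and every $\delta\in(0,t^n)$ each of the two terms is attained up to a dimensional constant, and at $\delta=t^n$ there is no bound at all (Appendix~\ref{examples}). The first term is the larger one exactly when $\delta\le t^{2n-3}$. Thus for $n=2,3$ the estimate $O(t^{-1/2}\delta^{1/2})$ holds for all $\delta<t^n$. For $n\ge4$ it holds up to $\delta$ of order $t^{2n-3}$, beyond which a linear regime takes over.

We deduce Theorem~\ref{main} from two further results. The first determines the dependence on $t$ in the linear stability theorem of \cite{FHT}, which was left open there (see \cite[Conjecture 14.1]{FHT}).

\begin{thm}\label{linear}
There are constants $C_n,c_n>0$ such that the following hold.
\begin{enumerate}
\item If $\delta<\max\{c_nt,t^n\}$, then $|\co(A)\setminus A|\le C_nt^{-1}\delta|A|$.
\item If $\delta<t^n$, then $|\co(B)\setminus B|\le C_nt^{1-n}\delta|B|$.
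\end{enumerate}
\end{thm}

Both exponents of $t$ are optimal, as is the order of the range in (1). The second result has no hypothesis on the sets or on the deficit.

\begin{thm}\label{symdiff}
There is a constant $C_n$ such that, for all $t$ and $\delta$, some homothetic copy $B^*$ of $B$ with $|B^*|=|A|$ satisfies
$$|A\triangle B^*|\le C_nt^{-\frac12}\delta^{\frac12}|A|.$$
\end{thm}

We do not determine the optimal dependence of $C_n$ on $n$.

\subsection{Background}
Qualitative stability for arbitrary sets is due to Christ \cite{Christ}, and the first quantitative bound, with an exponent of $\delta$ depending on $t$, to Figalli and Jerison \cite{FJ}. Van Hintum and Keevash \cite{HK} extended that non-sharp bound to all $\delta<t^n$. The deficit in \cite{planar} is our $(1+\delta)^{1/n}-1$, which makes no difference to the order of the estimates.

The strongest earlier results on convex hulls are in \cite{FHT}. For $\delta$ below a threshold $d_{n,t}$, that paper proves the bound $O_n(t^{-1/2}\delta^{1/2})$ and the linear estimate
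$$\frac{|\co(A)\setminus A|}{|A|}+\frac{|\co(B)\setminus B|}{|B|}\le t^{-O(n^8)}\delta.$$
The optimal factor $t^{-1}$ was known for small $\delta$ in the plane \cite[Section 12]{planar} and for homothetic sets \cite{homothetic}.

Theorem~\ref{symdiff} was proved for two convex sets by Figalli, Maggi and Pratelli \cite{FMP}, for one convex set by Barchiesi and Julin \cite{BJ}, and for arbitrary sets with $\delta<d_{n,t}$ in \cite{FHT}. The smallness hypothesis matters when $t\to0$. For instance, Machado and Ramos \cite{MR} identify the available Brunn-Minkowski estimates as the obstacle to an optimal dependence on the interpolation parameter in their proof of Pr\'ekopa-Leindler stability.

Our proofs do not use the theorems of \cite{planar} or \cite{FHT}, but they borrow several ideas. Pl\"unnecke's inequality was applied to this problem by Ruzsa \cite{Ruzsa}. Pairing fibres by transport and then using one-dimensional stability appears in \cite{HK}, following work of Figalli and Jerison. The eigenvalue estimate for the Brenier map comes from \cite{FMP}, and integrating a one-sided Hessian bound along rays comes from \cite{FHTOT}. Filling in the interior and cutting out simplicial tubes are steps of \cite{FHT}. Triangulating along a concave envelope and averaging over smaller homothetic simplices are techniques of \cite{homothetic,supconv}.

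\subsection{Outline of Paper}
In Section~\ref{setup} we pass to sets of equal volume and list the results we quote. In Section~\ref{initial} we show that $A$ nearly fills its convex hull, that most fibres of $B$ are nearly intervals, and that $B$ satisfies a growth estimate.

In Section~\ref{transport} we bound the symmetric difference by $C(\sqrt{\delta/t}+|\co(A)\setminus A|)$. The Brenier map and its inverse both almost expand distances, so the map is almost a translation. The convex hull of $B$ plays no role here, which is what allows large deficits.

In Section~\ref{filling} we control the interior holes of $A$ and $B$. In Section~\ref{functional} we prove the analogue of Theorem~\ref{linear} for two functions on a common domain. The main point is that adding two instances of the sup-convolution inequality eliminates one of the functions. Iterating the resulting inequality away from a vertex costs $\sum_j(jt)^{-(n-1)}$, which is the source of the factor $t^{1-n}$.

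In Sections~\ref{tubes} and~\ref{local} we apply this to the heights of $A$ and $B$ in a tube, and so bound their convex hulls in narrow cones. In Section~\ref{global} we pass from narrow cones to the whole space. Sections~\ref{proofs} and~\ref{implication} complete the proofs, and Appendix~\ref{examples} contains the extremal examples.

\section{Setup}\label{setup}

\subsection{Equal volume reformulation}
Replacing $A,B$ by $A/t,B/(1-t)$ and rescaling, we assume from now on that
$$|A|=|B|=1,\qquad D:=tA+(1-t)B,\qquad |D|=1+\delta.$$
In proving Theorems~\ref{linear} and~\ref{symdiff} we may also assume that $A$ and $B$ are compact. Indeed, take compact $A_j\subset A$ and $B_j\subset B$ of equal volume tending to $1$, containing the first $j$ points of fixed countable dense subsets of $A$ and $B$. The volumes of their convex hulls converge to $|\co(A)|$ and $|\co(B)|$, and their deficits have upper limit at most $\delta$. The hypotheses on $\delta$ are strict inequalities and $\inf_v|A\triangle(B+v)|$ is attained, so both theorems pass to the limit.

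\subsection{Definitions}
We put $K=\co(A)$, $d=n-1$ and $s=t/(1-t)\le2t$. The closed ball of radius $u$ about $x$ is $\Ball(x,u)$, and $\Ball_u$ is the one about the origin $o$. For a compact subset $X$ of a line, $|X|$ is its length and $\gap(X)=|\co(X)\setminus X|$. For a bounded function $g$ on a convex set, $\widehat g$ is its least concave majorant.

\subsection{Quoted results}
The first result is a qualitative consequence of \cite[Theorem 1.3]{FJ}.

\begin{thm}[Figalli and Jerison]\label{FJthm}
For all $t_0,\eta>0$ there is $\delta_0=\delta_0(n,t_0,\eta)>0$ such that if $t\in[t_0,\frac12]$ and $\delta\le\delta_0$, then $|\co(A)\setminus A|\le\eta$.
\end{thm}

\begin{thm}[van Hintum and Keevash {\cite[Theorem 1.1]{HK}}]\label{HKthm}
If $\delta<t^n$, then $|\co(A\cup(B+v))|\le t^{-O(n^2)}$ for some $v$.
\end{thm}

\begin{thm}[Freiman; see {\cite[Theorem 1.1]{FJ}}]\label{Freiman}
For nonempty compact $X,Y\subset\R$,
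$$|X+Y|\ge|X|+|Y|+\min\big\{|X|,\ |Y|,\ \max\{\gap(X),\gap(Y)\}\big\}.$$
\end{thm}

\begin{thm}[Pl\"unnecke; see {\cite[Chapter 6]{TV}}]\label{Plun}
If $P,Q$ are nonempty finite subsets of an abelian group with $\#(P+Q)\le\kappa\#P$, then some nonempty $P'\subset P$ has $\#(P'+Q+Q)\le\kappa^2\#P'$.
\end{thm}

\begin{thm}[Brenier \cite{Brenier}, McCann \cite{McCann}]\label{BMc}
Let $F,G$ be compactly supported probability densities on $\R^m$. There is a convex function $\varphi$ such that $T=\nabla\varphi$ pushes $F$ forward to $G$. For $F$-almost every $x$, the Alexandrov Hessian $M(x)$ of $\varphi$ exists and is positive definite, $\det M(x)=F(x)/G(Tx)$, and the Legendre transform of $\varphi$ has Hessian $M(x)^{-1}$ at $Tx$. The map $T_tx=tx+(1-t)Tx$ pushes $F$ forward to a density $\mu$, and $F$-almost everywhere
$$\mu(T_tx)J(x)=F(x),\qquad\text{where } J=\det(tI+(1-t)M).$$
In particular, $\int_{\{F>0\}}w(T_tx)J(x)\,dx\le\int w$ for every Borel $w\ge0$.
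\end{thm}

\subsection{General observations}\label{genobs}
The function $u\mapsto\log(t+(1-t)e^u)-(1-t)u$ vanishes with its derivative at $0$, and its second derivative is at least $\frac t2e^{-|u|}$. Hence, with an absolute constant $c>0$,
\begin{equation}\label{amgm}
t+(1-t)a\ge a^{1-t}\big(1+ct\min\{1,\log^2a\}\big)\qquad(a>0).
\end{equation}

Apply Theorem~\ref{BMc} to the indicator functions of $A$ and $B$. Redefine $\varphi$ to be $+\infty$ outside $K$, and let $\psi$ be its Legendre transform. Then $\psi$ is finite and all its subgradients lie in $K$. Call $x\in A$ \emph{regular} if it is interior to $K$, the pointwise conclusions of Theorem~\ref{BMc} hold at $x$, and $Tx\in B$. Almost every $x\in A$ is regular, and then $\nabla\psi(Tx)=x$.

\begin{obs}\label{eigen}
Let $\lambda_i(x)$ be the eigenvalues of $M(x)$. Their product is $1$, so \eqref{amgm} gives $J\ge1+ct\min\{1,\max_i\log^2\lambda_i\}$. Since $\int_AJ\le|D|$, we obtain
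$$\int_A\min\{1,\max_i\log^2\lambda_i\}\le C\delta/t.$$
Moreover $\mu\le\mathbf 1_D$ almost everywhere, and $\int(\mathbf 1_D-\mu)=\delta$.
\end{obs}

\subsection{Preliminary affine transformation and constants}
The letters $C,c$ denote positive constants depending only on $n$, which may change between occurrences. From Section~\ref{growthsec} to Section~\ref{local} we assume that $\delta<c_*t$, with $c_*=c_*(n)$ small. Proposition~\ref{coarse} then gives $|K|\le2$. By John's theorem we may apply a volume preserving affine map to both sets so that
$$\Ball_r\subset K\subset\Ball_R,$$
where $r,R>0$ depend only on $n$. After $r$ and $R$ we choose a tube width $\rho$ (Section~\ref{tubes}), then a small tolerance $\eta$, and finally $c_*$. No constant $C$ or $c$ before Section~\ref{proofs} depends on $\eta$ or $c_*$.

\section{Initial structural results}\label{initial}
We prove three preliminary propositions, each uniform as $t\to0$.

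\subsection{Showing that $A$ nearly fills $K$}
\begin{prop}\label{coarse}
For every $\eta>0$, if $c_*$ is sufficiently small and $\delta<c_*t$, then $|K\setminus A|\le\eta$.
\end{prop}

\begin{lem}\label{doubling}
We have $\left|\frac12(A+A)\right|^{1/n}\le1+t+\delta/t$.
\end{lem}
\begin{proof}
Put $\kappa=|B+sA|=(1+s)^n(1+\delta)$ and $\square=[0,\epsilon]^n$. Let $P$ and $Q$ be the sets of $p\in\epsilon\mathbb Z^n$ for which $p+\square$ meets $B$ and $sA+\square$, respectively. By compactness, as $\epsilon\to0$ we have $\epsilon^n\#P\to1$ and $\epsilon^n\#(P+Q)\le\kappa+o(1)$. Take $P'$ from Theorem~\ref{Plun} and put $X=P'+\square$, so that $0<|X|\le1+o(1)$.

Using $sA+\square\subset Q+\square$ twice gives $X+sA+sA\subset P'+Q+Q+\square$. By the Brunn-Minkowski inequality,
$$|X|^{1/n}+s|A+A|^{1/n}\le(\kappa+o(1))^{2/n}|X|^{1/n}.$$
Hence $s|A+A|^{1/n}\le\kappa^{2/n}-1\le(1+s)^2(1+\delta)-1$. Divide by $2s$, and use $s/2\le t$ and $(1+s)^2/(2s)\le1/t$.
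\end{proof}

\begin{proof}[Proof of Proposition~\ref{coarse}]
If $t$ and $c_*$ are below a suitable $t_0=t_0(n,\eta)$, then by Lemma~\ref{doubling} we may apply Theorem~\ref{FJthm} to the pair $(A,A)$ with ratio $\frac12$. If $t\ge t_0$, apply it to $(A,B)$.
\end{proof}

\subsection{Showing that most fibres of $B$ are nearly intervals}
\begin{prop}\label{fibres}
For every direction, integration over the lines $\ell$ in that direction gives
$$\int\min\{|B\cap\ell|,\gap(B\cap\ell)\}\,d\ell\le C\delta/t.$$
\end{prop}
\begin{proof}
Write $A_x,B_x,D_x$ for the fibres over $x\in\R^d$. In this proof $T$ and $J$ come from Theorem~\ref{BMc} for $F(x)=|A_x|$ and $G(y)=|B_y|$. For $F$-almost every $x$, put $y=Tx$, $z=T_tx$ and $a=G(y)/F(x)$. Then $J(x)\ge a^{t-1}$ by \eqref{amgm}. Since $D_z\supset tA_x+(1-t)B_y$, Theorem~\ref{Freiman} gives
$$\frac{|D_z|J(x)}{F(x)}\ge(t+(1-t)a)a^{t-1}+ta^{t-1}\min\left\{1,a,\frac{\gap(B_y)}{F(x)}\right\}.$$
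By \eqref{amgm} the first term is at least $1$, and at least $1+ct$ if $a\notin[\frac12,2]$. If $a\in[\frac12,2]$, the second term is at least $\frac t4\min\{1,\gap(B_y)/G(y)\}$. Integrating against $F$ gives
$$1+\delta\ge1+ct\int\min\{G(y),\gap(B_y)\}\,dy.\qedhere$$
\end{proof}

\subsection{Showing that the mass of $B$ grows at a definite rate}\label{growthsec}
The next proposition is a finite-step version of the usual density estimates for nearly isoperimetric sets. Put $\sigma=4Rt$.

\begin{prop}\label{growth}
\begin{enumerate}
\item After translating $B$, we have $|B\setminus\Ball_C|\le C\delta/t$.
\item If $\delta<t^n$, then $|B\cap\Ball(p,k\sigma)|\ge\min\{\frac14,ckt\}^n$ for every $p\in B$ and every integer $k\ge3$.
\end{enumerate}
\end{prop}
\begin{proof}
If $b,b'\in B$ and $|b-b'|>\sigma$, then $tA+(1-t)b$ and $tA+(1-t)b'$ are disjoint. Let $\zeta$ be a $1$-Lipschitz function and put $m(u)=|B\cap\{\zeta\le u\}|$. Apply the Brunn-Minkowski inequality to $A$ and each of $B\cap\{\zeta\le u\}$ and $B\cap\{\zeta>u+\sigma\}$. The second sum has volume at least $1-m(u+\sigma)$. So if the first set is nonempty and $a=m(u)^{1/n}$, then
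\begin{equation}\label{step}
m(u+\sigma)\ge\big(a+t(1-a)\big)^n-\delta.
\end{equation}

For (1), put $c_0=\frac12(1-2^{-1/n})$. If $0<m(u)\le\frac12$ and $\delta\le c_0ta^{n-1}$, then \eqref{step} gives $m(u+\sigma)^{1/n}\ge a+c_0t$. Iterating at most $C/t$ times, we find $m(u+C)>\frac12$. Translate $B$ so that each coordinate hyperplane bisects it, and take $\zeta=\pm x_i$. Then $m(0)=\frac12$, and so $m(-C)\le(\delta/(c_0t))^{n/(n-1)}\le C\delta/t$.

For (2), take $\zeta(x)=|x-p|$. We first show that $m(3\sigma)\ge t^n$. Suppose not. If some $p'\in B$ has $\sigma<|p'-p|\le2\sigma$, then the sums of $A$ with $\{p\}$, $\{p'\}$ and $B\setminus\Ball(p,3\sigma)$ are disjoint. Thus $1+\delta\ge2t^n+1-m(3\sigma)>1+t^n$, a contradiction. Otherwise $m(2\sigma)=m(\sigma)=a^n$ with $a<t$, and \eqref{step} gives the contradiction
$$\delta\ge(t+(1-t)a)^n-a^n\ge t^n+n(1-t)t^{n-1}a-a^n\ge t^n.$$
Finally, if $t\le a\le\frac14$, then \eqref{step} and $\delta<ta^{n-1}$ give $m(u+\sigma)\ge a^n+\frac12ta^{n-1}$. Hence $m(u+\sigma)^{1/n}\ge a+ct$, and (2) follows by induction.
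\end{proof}

\section{Bounding the symmetric difference}\label{transport}
Put $\epsilon=\sqrt{\delta/t}+|K\setminus A|$. By Proposition~\ref{coarse}, we may assume $\epsilon$ is as small as we like.

\begin{prop}\label{close}
There is $v\in\R^n$ with $|B\triangle(K+v)|\le C\epsilon$.
\end{prop}

For a convex function $\chi$, let $E_\chi=(1-\lambda_{\min}(D^2\chi))_+$ where the Alexandrov Hessian exists, and $E_\chi=1$ elsewhere. Along any line, the distributional second derivative of $\chi$ is at least $1-E_\chi$, because its singular part is nonnegative. By Observation~\ref{eigen} and the Cauchy-Schwarz inequality,
\begin{equation}\label{Ebound}
\int_KE_\varphi+\int_BE_\psi\le C\epsilon.
\end{equation}
For a line $\ell$ put
$$e_A(\ell)=\int_{K\cap\ell}E_\varphi,\qquad e_B(\ell)=\int_{B\cap\ell}E_\psi+\gap(B\cap\ell).$$
Write $xx'$ for the line through $x$ and $x'$. For distinct regular $x,x'$ with images $y,y'$ under $T$, put $e(x,x')=e_A(xx')+e_B(yy')$, and put $e(x,x)=0$.

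\begin{lem}\label{taylor}
Let $u(x)=\varphi(x)-\frac12|x|^2$. For all regular $x,x'$,
$$|u(x')-u(x)-(Tx-x)\cdot(x'-x)|\le2R\,e(x,x').$$
\end{lem}
\begin{proof}
Put $l=|x-x'|$, $e_A=e_A(xx')$, $e_B=e_B(yy')$, and
$$\beta=\varphi(x')-\varphi(x)-y\cdot(x'-x),\qquad\beta'=\varphi(x)-\varphi(x')-y'\cdot(x-x').$$
Integrating the second derivative of $\varphi$ along $[x,x']$ gives $\beta,\beta'\ge\frac12l^2-le_A$. Integrating that of $\psi$ along $[y,y']$ gives
$$(x-x')\cdot(y-y')\ge|y-y'|\,(|y-y'|-e_B),$$
so $|y-y'|\le l+e_B$. Therefore $\beta+\beta'=(x-x')\cdot(y-y')\le l^2+le_B$. It follows that $|\beta-\frac12l^2|\le l(e_A+e_B)$, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{close}]
Translate $B$ as in Proposition~\ref{growth}(1), so that $B_0=B\cap\Ball_C$ has $|B\setminus B_0|\le C\epsilon$. Define
$$I_A(x)=\int_{S^{n-1}}e_A(x+\R\theta)\,d\theta,\qquad I_B(y)=\int_{S^{n-1}}\min\{1,e_B(y+\R\theta)\}\,d\theta.$$
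Each line has $|B_0\cap\ell|\le\min\{C,|B\cap\ell|\}$. So Fubini's theorem, \eqref{Ebound} and Proposition~\ref{fibres} give
$$\int_KI_A+\int_{B_0}I_B\le C\epsilon.$$

Fix $n+1$ balls of radius $c$ in $\Ball_{r/4}$ such that any choice of one point from each spans a simplex of volume at least $c$. In the $i$th ball, the regular points $x$ with $Tx\in B_0$ have measure at least $c$. Choose $x_i$ uniformly among them, independently for $i=0,\dots,n$, and put $y_i=Tx_i$. The means of $I_A(x_i)$ and $I_B(y_i)$ are at most $C\epsilon$. By polar coordinates about $x_i$ and $y_i$, so is the mean of $\min\{1,e(x_i,x_j)\}$. Hence we can fix the points so that
$$I_A(x_i),\ I_B(y_i),\ e(x_i,x_j)\le C\epsilon\qquad\text{for all }i,j.$$

Define $v$ by $v\cdot(x_i-x_0)=u(x_i)-u(x_0)$ for $1\le i\le n$. Applying Lemma~\ref{taylor} with $x'=x_i$ and $x'=x_0$ and subtracting, we get
\begin{equation}\label{disp}
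|Tx-x-v|\le C\max_ie(x,x_i)\qquad\text{for all regular }x.
\end{equation}
In particular $|y_i-x_i-v|\le C\epsilon$, so $y_i-v\in\Ball_{r/2}$.

Now suppose $y=Tx\in B_0$ and $y-v\notin K$. Since $x\in K$, the distance $|y-v-x|$ is at least the distance from either $x$ or $y-v$ to $\partial K$. By \eqref{disp}, for some $i$ we have
$$\dist(x,\partial K)\le Ce_A(xx_i)\qquad\text{or}\qquad\dist(y-v,\partial K)\le Ce_B(yy_i).$$
On a ray starting in $\Ball_{r/2}$, the distance of a point to $\partial K$ is at least $c$ times its distance to the point where the ray crosses $\partial K$. By polar coordinates about $x_i$, the points $x\in K$ satisfying the first alternative have measure at most $CI_A(x_i)$. Since $B_0$ is bounded, the points $y\in B_0$ satisfying the second have measure at most $CI_B(y_i)$. As $T$ preserves measure, $|B\setminus(K+v)|\le C\epsilon$. Finally, $|K|\le|B|+\epsilon$.
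\end{proof}

From now on we translate $B$ so that $v=0$, and take $c_*$ so small that
\begin{equation}\label{standing}
|K\setminus A|\le\eta\qquad\text{and}\qquad|K\triangle B|\le\eta.
\end{equation}

\section{Filling in the interior}\label{filling}
We show that $B$ has few interior holes, and that those of $A$ can be filled at negligible cost. Put
$$A^+=A\cup0.95K,\qquad D^+=tA^++(1-t)B.$$

\begin{prop}\label{holes}
We have $|\frac34K\setminus B|\le C\delta/t$.
\end{prop}

\begin{prop}\label{fill}
We have $|D^+\setminus D|\le C\delta$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{holes}]
Let $w\in\frac34K\setminus B$, so that $\Ball(w,r/4)\subset K$. Call a direction $\theta$ good for $w$ if each of the two segments $w\pm[0,r/4]\theta$ meets $B$ in length at least $r/8$. By \eqref{standing} and polar coordinates, at least half of all directions are good for $w$.

Fix $\theta$ and a line $\ell$ parallel to it. The points $w\in\ell\cap(\frac34K\setminus B)$ for which $\theta$ is good have length at most $\min\{2R,\gap(B\cap\ell)\}$, and there are none unless $|B\cap\ell|\ge r/4$. So their length is at most $C\min\{|B\cap\ell|,\gap(B\cap\ell)\}$. Integrate over $\ell$ using Proposition~\ref{fibres}, and then over $\theta$.
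\end{proof}

\begin{proof}[Proof of Proposition~\ref{fill}]
We use the notation of Section~\ref{genobs}. Let $z\in D^+\setminus D$, and write $z=tx+(1-t)y$ with $x\in0.95K$ and $y\in B$. With $\kappa=r/20$ we have $\Ball(x,\kappa)\subset K$. If $y'\in B\cap\Ball(y,\kappa s)$, then $x+(y-y')/s$ lies in $K$, and it is not in $A$ because $z\notin D$. Hence
$$|B\cap\Ball(y,\kappa s)|\le s^n|K\setminus A|\le(2t)^n\eta.$$
Take a subgradient $\xi\in K$ of $\psi$ at $y$, and put $z'=t\xi+(1-t)y$. For regular $x'$, monotonicity gives $(x'-\xi)\cdot(Tx'-y)\ge0$, and so $|T_tx'-z'|\ge(1-t)|Tx'-y|$. Therefore
$$\int_{\Ball(z',\kappa t)}\mu\le|B\cap\Ball(y,\kappa s)|\le(2t)^n\eta.$$
On the other hand $D\supset tA+(1-t)y$, and $K\cap\Ball(\xi,\kappa)$ contains a translate of $\frac{\kappa}{2R}K$. So
$$|D\cap\Ball(z',\kappa t)|\ge t^n|A\cap\Ball(\xi,\kappa)|\ge(c-\eta)t^n.$$
Since $\eta$ is small and $\mathbf 1_D-\mu\ge0$, we conclude that $\int_{\Ball(z,3Rt)}(\mathbf 1_D-\mu)\ge ct^n$. Integrating over $z\in D^+\setminus D$ and using Observation~\ref{eigen} gives $ct^n|D^+\setminus D|\le Ct^n\delta$.
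\end{proof}

\section{An inequality for two functions}\label{functional}
This section is independent of the previous ones. Its main result is the following; for $\tau=\frac12$ and $d\le3$, the best constant is found in \cite[Theorem 1.5]{supconv}.

\begin{prop}\label{func}
Let $\Omega$ be a $d$-simplex with $d\ge1$, and let $\tau\in(0,1)$. Suppose bounded Borel functions $f,g,h$ on $\Omega$ satisfy
$$h(\tau x+(1-\tau)y)\ge\tau f(x)+(1-\tau)g(y)\qquad(x,y\in\Omega).$$
Put $\Delta=\int_\Omega(h-\tau f-(1-\tau)g)$. Then
$$\int_\Omega(\widehat f-f)\le\frac{C_d\Delta}{\tau(1-\tau)^d}\qquad\text{and}\qquad\int_\Omega(\widehat g-g)\le\frac{C_d\Delta}{\tau^d(1-\tau)}.$$
\end{prop}

A \emph{homothet of ratio} $a\in[0,1]$ in $\Omega$ is a set $W=(1-a)w+a\Omega$ with $w\in\Omega$. Convex combinations of homothets are homothets. For a vertex $v$, write $\Omega_{v,a}=(1-a)v+a\Omega$. Given a function $\phi$, let $\Phi(W)$ be its mean over $W$, that is, the mean of $\phi((1-a)w+ax)$ over $x\in\Omega$. The next lemma will be used again in Section~\ref{global}.

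\begin{lem}\label{simplex}
Let $\phi\ge0$ be a bounded Borel function on $\Omega$. Suppose there are $E\ge0$ and $\lambda\in[\frac14,\frac12]$ such that the following hold for every $a\in(0,1]$.
\begin{itemize}
\item[(T)] For all homothets $W_0,W_1$ of ratio $a$,
$$\int_0^1\Phi((1-\theta)W_0+\theta W_1)\,d\theta\le\tfrac12\big(\Phi(W_0)+\Phi(W_1)\big)+Ea^{-d}.$$
\item[(V)] For every vertex $v$,
$$\Phi(\Omega_{v,\lambda a})+\Phi(\Omega_{v,(1-\lambda)a})\le\Phi(\Omega_{v,a})+Ea^{-d}.$$
\end{itemize}
Then $\Phi(\Omega)\le C_dE$.
\end{lem}
\begin{proof}
Since $\Omega_{v,\lambda a}\subset\Omega_{v,(1-\lambda)a}$ and $\phi\ge0$, we have $\Phi(\Omega_{v,(1-\lambda)a})\ge3^{-d}\Phi(\Omega_{v,\lambda a})$. With $q=(1+3^{-d})^{-1}$, condition (V) therefore gives $\Phi(\Omega_{v,\lambda a})\le q\Phi(\Omega_{v,a})+Ea^{-d}$. Fix $m$ with $2^m\ge d+1$, and from now on put $a=\lambda^m$. By iteration,
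$$\Phi(\Omega_{v,a})\le q^m\Phi(\Omega)+C_{d,m}E.$$

For a face $F$ of $\Omega$, including $\Omega$ itself, let $S_F$ be the mean of $\Phi((1-a)w+a\Omega)$ over $w\in F$. We have just bounded $S_F$ for vertices. If $\dim F=k\ge1$, foliate $F$ by segments parallel to one of its edges. Their endpoints lie in two facets $F',F''$ of $F$. The two endpoints of the segment through a uniform point of $F$ have densities at most $k$ with respect to the uniform probability measures on $F'$ and $F''$. So (T) gives $S_F\le\frac k2(S_{F'}+S_{F''})+Ea^{-d}$. By induction on $k$,
\begin{equation}\label{faces}
S_F\le d!\,q^m\Phi(\Omega)+C_{d,m}E\qquad\text{for every face }F.
\end{equation}

Next we claim that
\begin{equation}\label{cover}
\Phi(\Omega)\le(2d+2)^d\sum_FS_F.
\end{equation}
Put $b=a/(2d+2)$. It suffices to find, for each $x\in\Omega$, a face $F$ such that a uniform $w\in F$ has $x\in(1-a)w+a\Omega$ with probability at least $b^d$. Let $x_i$ be the barycentric coordinates of $x$, and let $F$ be spanned by the vertices indexed by $I=\{i:x_i\ge b\}$. Let $x_{i_0}$ be the largest coordinate, so that $x_{i_0}\ge\frac1{d+1}\ge a$. Choose $u_i\in[0,b]$ freely for $i\in I\setminus\{i_0\}$, and define $u_{i_0}$ by
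$$\sum_{i\in I}u_i=\sum_{i\in I}x_i-(1-a).$$
The right side lies in $[a/2,a]$, so $u_{i_0}\in[0,a]$. The coordinates $w_i=(x_i-u_i)/(1-a)$ for $i\in I$ thus define a point $w\in F$ with $x\in(1-a)w+a\Omega$. These points have probability at least $b^{\dim F}\ge b^d$, which proves \eqref{cover}.

Combine \eqref{faces} and \eqref{cover}, and choose $m=m(d)$ so that $2^{d+1}(2d+2)^dd!\,q^m\le\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{func}]
By symmetry it suffices to treat $g$. Put $\nu=h-\tau f-(1-\tau)g\ge0$.

\textbf{Reduction.} For a finite set $V\subset\Omega$ containing the vertices, let $g_V$ be the least concave function with $g_V\ge g$ on $V$. Along a suitable increasing sequence of such sets, $g_V\uparrow\widehat g$ on a countable dense subset of $\Omega$, and hence throughout the interior. Replacing $g$ by $\min\{g,g_V\}$ preserves the hypothesis and increases $\Delta$ by $o(1)$. So we may assume $\widehat g=g_V$. Then $\Omega$ decomposes into simplices on each of which $\widehat g$ is affine and agrees with $g$ at the vertices. Both integrals are additive, so we may assume $\Omega$ is one of these simplices.

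Put $\phi=\widehat g-g$ and $\chi=\widehat g-f$. Then $\phi\ge0$ vanishes at the vertices, and for $z=\tau x+(1-\tau)y$ the hypothesis reads
\begin{equation}\label{basic}
\tau\chi(z)+(1-\tau)\phi(z)\le\tau\chi(x)+(1-\tau)\phi(y)+\nu(z).
\end{equation}
Let $N$ be the mean of $\nu$ over $\Omega$. Its mean over a homothet of ratio $a$ is at most $Na^{-d}$.

\textbf{Condition (T).} On any segment in $\Omega$, parametrized by $[0,1]$, we claim that
\begin{equation}\label{trap}
\int_0^1\phi\le\frac{\phi(0)+\phi(1)}2+\frac1{\tau(1-\tau)}\int_0^1\nu.
\end{equation}
Subtracting the same affine function from $\phi$ and $\chi$ preserves \eqref{basic}, so we may assume $\phi(0)=\phi(1)=0$. Choose $b\in[0,1]$ with $\chi(b)\le\int_0^1\chi$. Move $(x,y)$ along the polygonal path through $(0,0)$, $(b,0)$, $(b,1)$, $(1,1)$. Then $z$ traverses $[0,1]$, and integrating \eqref{basic} in $z$ gives
$$\tau\int\chi+(1-\tau)\int\phi\le\tau^2\int\chi+\tau(1-\tau)\chi(b)+(1-\tau)^2\int\phi+\int\nu.$$
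This implies \eqref{trap}, which for $d=1$ already completes the proof. For $d\ge2$, averaging \eqref{trap} over the segments joining corresponding points of $W_0$ and $W_1$ gives (T) with $E=N/(\tau(1-\tau))$.

\textbf{Condition (V).} Given $y,y'\in\Omega$, put
$$z=\frac{y+\tau y'}{1+\tau},\qquad z'=\frac{y'+\tau y}{1+\tau}.$$
Then $z=\tau z'+(1-\tau)y$ and $z'=\tau z+(1-\tau)y'$. When we add the two corresponding instances of \eqref{basic}, the function $\chi$ cancels:
\begin{equation}\label{twopoint}
\phi(z)+\phi(z')\le\phi(y)+\phi(y')+\frac{\nu(z)+\nu(z')}{1-\tau}.
\end{equation}
Put $\lambda_j=\frac12\big(1-(\frac{1-\tau}{1+\tau})^j\big)$, and let $k$ be least with $\lambda_k\ge\frac14$. For $1\le j\le k$ we have $\lambda_j-\lambda_{j-1}\ge\tau/4$, so $\lambda_j\ge j\tau/4$. Apply \eqref{twopoint} to
$$y=v+\lambda_{j-1}a(x-v),\qquad y'=v+(1-\lambda_{j-1})a(x-v).$$
The points $z,z'$ are given by the same formulas with $\lambda_j$ in place of $\lambda_{j-1}$. Average over $x\in\Omega$, sum over $1\le j\le k$, and use $\phi(v)=0$. Since $d\ge2$,
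$$\Phi(\Omega_{v,\lambda_ka})+\Phi(\Omega_{v,(1-\lambda_k)a})-\Phi(\Omega_{v,a})\le\frac{2N}{1-\tau}\sum_{j\ge1}\Big(\frac{j\tau a}4\Big)^{-d}\le\frac{C_dN}{\tau^d(1-\tau)}a^{-d}.$$
This is (V) with $\lambda=\lambda_k$, and Lemma~\ref{simplex} completes the proof.
\end{proof}

\section{Cutting out a tube}\label{tubes}
Fix any orthogonal decomposition $\R^n=\R^d\times\R$, and let $H\in[r,R]$ be the height at which the positive vertical axis leaves $K$. Let $\Omega\subset\R^d$ be a regular simplex centred at the origin with circumradius $\rho$, and put $U=\Omega\times[-\rho,\infty)$. Since $K$ is convex and $\Ball_r\subset K\subset\Ball_R$, we can fix $\rho=\rho(n)\le r/100$ so that
\begin{equation}\label{rho}
\begin{gathered}
\Omega\times[-\rho-\tfrac r2,\,0.9H]\subset0.95K,\qquad K\cap U\subset\Omega\times[-\rho,\,1.1H-\rho],\\
2\Omega\times[-2\rho,\,0.6H]\subset\tfrac34K.
\end{gathered}
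\end{equation}
We now adjust $B$ by a homothety so that the deficit localizes to $U$.

\begin{prop}\label{tube}
There are $\lambda>0$ and $w\in\R^n$ with $|\lambda-1|+|w|\le C\eta$ such that, for
$$B'=\frac{B-w}\lambda,\qquad\tau=\frac t{t+(1-t)\lambda},\qquad D'=\tau A^++(1-\tau)B',$$
we have $|D'\cap U|\le\tau|A\cap U|+(1-\tau)|B'\cap U|+C\delta$.
\end{prop}
\begin{proof}
Write $U$ as an intersection of half-spaces $\Pi_0,\dots,\Pi_n$. We successively choose translates $\Pi_j'$ of $\Pi_j$, shifted by at most $C\eta$, with
$$|B\cap\Pi_0'\cap\dots\cap\Pi_j'|=|A\cap\Pi_0\cap\dots\cap\Pi_j|.$$
To see that this is possible, note that the portions of $A$ and $B$ left by the earlier cuts both differ from $K\cap\Pi_0\cap\dots\cap\Pi_{j-1}$ by volume at most $C\eta$, by \eqref{standing}. That set contains a ball of radius $c$ centred on $\partial\Pi_j$, so the intermediate value theorem gives $\Pi_j'$. As $\Omega$ is a simplex, there are $\lambda,w$ with $\Pi_j'=\lambda\Pi_j+w$ for all $j$, and $|\lambda-1|+|w|\le C\eta$.

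Put $\Lambda=t+(1-t)\lambda$ and $V=|A\cap U|$. The $j$th cut discards equal volumes from $A$ and $B$. The weighted sum of the two discarded pieces lies in $t\Pi_i+(1-t)\Pi_i'$ for $i<j$, and is disjoint from $t\Pi_j+(1-t)\Pi_j'$. So these sums are disjoint from each other and from $\Lambda U+(1-t)w$. By the Brunn-Minkowski inequality their total volume is at least $1-V$. Together with Proposition~\ref{fill}, this gives
$$|D^+\cap(\Lambda U+(1-t)w)|\le V+C\delta.$$
Now $D'=(D^+-(1-t)w)/\Lambda$ and $\Lambda^{-1}=\tau+(1-\tau)\lambda^{-1}$. By convexity of $u\mapsto u^n$,
$$|D'\cap U|\le\Lambda^{-n}V+C\delta\le\tau V+(1-\tau)\lambda^{-n}V+C\delta.$$
Finally, $\lambda^{-n}V=|B'\cap U|$.
\end{proof}

Since $\eta$ is small, $0.9t\le\tau\le1.1t\le0.55$. For $X\subset\R^n$ and $x\in\Omega$, we now write
$$X_x=\{u\ge0:(x,u-\rho)\in X\}.$$

\begin{obs}\label{tubeobs}
For all $x,y\in\Omega$ we have
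$$[0,0.9H]\subset A^+_x\subset[0,1.1H]\qquad\text{and}\qquad\tau A^+_x+(1-\tau)B'_y\subset D'_{\tau x+(1-\tau)y}.$$
By \eqref{rho} and Proposition~\ref{holes}, the set $Z_0=\{y\in\Omega:|B'_y|<0.4H\}$ has $|Z_0|\le C\delta/t$.
\end{obs}

\section{Bounding the convex hulls in narrow cones}\label{local}
Suppose $\delta<t^n$. Proposition~\ref{growth}(2) with $k=\lceil3/t\rceil$ gives $|B\cap\Ball(p,C)|\ge c>\eta$ for every $p\in B$. By \eqref{standing} this ball meets $K$. Hence $B\subset\Ball_{R'}$ for some $R'=R'(n)\ge R$.

Put $r'=r/20$, and fix $\alpha=\alpha(n)>0$ so that the circular cone of half-angle $\alpha$ about the positive vertical axis meets $\Ball_{R'}$ inside $\frac14\Omega\times[0,\infty)$. All cones are closed and have apex $o$.

\begin{prop}\label{cones}
For every circular cone $\Gamma$ of half-angle $\alpha$, the following hold.
\begin{enumerate}
\item $|\co((A\cup\Ball_{r'})\cap\Gamma)\setminus A|\le Ct^{-1}\delta$.
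\item If $\delta<t^n$, then $|\co((B\cup\Ball_{r'})\cap\Gamma)\setminus B|\le Ct^{1-n}\delta$.
\end{enumerate}
\end{prop}

We take the axis of $\Gamma$ to be vertical, and use the notation of Section~\ref{tubes}.

\subsection{The smaller set}
\begin{proof}[Proof of Proposition~\ref{cones}(1)]
On $\Omega$ define
$$f(x)=\max A^+_x,\qquad g(y)=|B'_y|-3H\tau\mathbf 1_{Z_0}(y),\qquad h(z)=|D'_z|.$$
We check the hypothesis of Proposition~\ref{func} at $z=\tau x+(1-\tau)y$. If $y\in Z_0$, then $h(z)\ge(1-\tau)|B'_y|\ge\tau f(x)+(1-\tau)g(y)$. If $y\notin Z_0$, then both $\tau A_x^+$ and $(1-\tau)B'_y$ have length at least $0.2\tau H\ge\gap(\tau A^+_x)$. Theorem~\ref{Freiman} then gives $h(z)\ge\tau f(x)+(1-\tau)|B'_y|$, as required.

By Proposition~\ref{tube} and Observation~\ref{tubeobs},
$$\int_\Omega\big(h(x)-\tau|A_x|-(1-\tau)g(x)\big)\,dx\le C\delta.$$
The integrand is the sum of the nonnegative functions $h-\tau f-(1-\tau)g$ and $\tau(f(x)-|A_x|)$. So Proposition~\ref{func} gives $\int_\Omega(\widehat f(x)-|A_x|)\,dx\le C\delta/t$. The convex set $\{(x,u-\rho):x\in\Omega,\ 0\le u\le\widehat f(x)\}$ contains $A^+\cap U\supset(A\cup\Ball_{r'})\cap\Gamma$, and the result follows.
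\end{proof}

\subsection{The larger set}
Assume $\delta<t^n$. The new difficulty is that an isolated point of $B$ adds at most $t^n$ to the deficit, however far away it is. We therefore have to compare the top of $B'$ with the lengths of the fibres of $D'$. Define
$$f(x)=|A_x^+|,\qquad g(y)=\sup\big(B'_y\cup\{H/10\}\big),\qquad\nu(z)=|D'_z|-\tau|A^+_z|-(1-\tau)|B'_z|.$$
We have $\int_\Omega\nu\le C\delta$ by Proposition~\ref{tube}. Also $\nu\ge0$ outside $Z_0$, and $\nu\ge-C\tau$ everywhere. Hence, with $Z=Z_0\cup\{\nu\ge\tau r/2\}$,
\begin{equation}\label{Zbound}
\int_\Omega|\nu|\le C\delta\le Ct^n\qquad\text{and}\qquad|Z|\le C\delta/t\le Ct^{n-1}.
\end{equation}

\begin{lem}\label{offZ}
Let $x,y\in\Omega$, and suppose $z=\tau x+(1-\tau)y\notin Z$. Then $|D'_z|\ge\tau f(x)+(1-\tau)g(y)$.
\end{lem}
\begin{proof}
Put $X=\tau A_z^+$, $Y=(1-\tau)B'_z$ and $l=0.9\tau H$, so that $|X|\le1.1\tau H$. Since $z\notin Z$,
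\begin{equation}\label{unsat}
|D'_z|<|X|+|Y|+\tau r/2\le|Y|+2l.
\end{equation}
By \eqref{rho}, $D'_z$ contains both $X+Y$ and $(Y+[-\tau r/2,l])\cap[0,\infty)$. If $\min Y>\tau r/2$, the interval of length $\tau r/2$ just below $\min Y$ would contradict the first inequality in \eqref{unsat}. If $\co(Y)\setminus Y$ contained an interval of length $l$, then $|Y+[0,l]|\ge|Y|+2l$, again contradicting \eqref{unsat}. Therefore
$$D'_z\supset[0,\max Y+l].$$

If $g(y)=H/10$, the conclusion follows because $\max Y\ge0.4(1-\tau)H$, $f\le1.1H$ and $\tau\le0.55$. Otherwise put $\beta=(1-\tau)g(y)$. Then $D'_z\supset\beta+\tau A_x^+\supset[\beta,\beta+l]$, so \eqref{unsat} forces $\beta\le\max Y+l$. Hence $D'_z\supset[0,\beta]\cup(\beta+\tau A_x^+)$, which has length $\beta+\tau f(x)$.
\end{proof}

\begin{lem}\label{onZ}
Let $x,y\in\frac12\Omega$ and $z=\tau x+(1-\tau)y$. Then $|D'_z|\ge\tau f(x)+(1-\tau)g(y)-Ct$.
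\end{lem}
\begin{proof}
Since $f,g\le C$, we may assume that $t$ is smaller than any given dimensional constant. We first find a point $y_0\in\frac23\Omega\setminus Z$ with
\begin{equation}\label{yzero}
|y_0-y|\le Ct\qquad\text{and}\qquad g(y_0)\ge g(y)-Ct.
\end{equation}
If $g(y)=H/10$, this follows from the bound on $|Z|$ in \eqref{Zbound}. Otherwise $p=(y,g(y)-\rho)\in B'$. Let $k$ be a large dimensional constant, and let $t$ be small in terms of $k$. The ball $\Ball(p,5Rkt)$ lies in $\frac23\Omega\times[0,\infty)$, and by Proposition~\ref{growth}(2) it contains volume at least $c(kt)^n$ of $B'$. The projection of this part of $B'$ to $\Omega$ has measure at least $c(kt)^{n-1}$, which exceeds $|Z|$ for large $k$. Any point of the projection outside $Z$ satisfies \eqref{yzero}. Lemma~\ref{offZ}, with both of its points equal to $y_0$, now gives
$$|D'_{y_0}|\ge(1-\tau)g(y)-Ct.$$

It remains to move from $y_0$ to $z$. There is $c_1=c_1(n)>0$ such that if $y'\in\frac34\Omega$ and $|z'-y'|\le c_1t$, then $z'\in\tau\Omega+(1-\tau)y'$. In that case
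$$|D'_{z'}|\ge(1-\tau)|B'_{y'}|\ge|D'_{y'}|-Ct-\nu(y').$$
By \eqref{Zbound}, every ball of radius $c_1t/4$ in $\Omega$ contains a point at which $\nu\le Ct$. Since $|z-y_0|\le Ct$, we can join $y_0$ to $z$ by at most $C$ steps of length at most $c_1t$, each starting at a point of $\frac34\Omega$ where $\nu\le Ct$. Thus $|D'_z|\ge|D'_{y_0}|-Ct$. As $\tau f(x)\le Ct$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cones}(2)]
By Lemmas~\ref{offZ} and~\ref{onZ}, the functions $f$, $g$ and $h(z)=|D'_z|+Ct\mathbf 1_Z(z)$ satisfy the hypothesis of Proposition~\ref{func} on $\frac12\Omega$. By \eqref{Zbound},
$$\int_{\frac12\Omega}\big(h(y)-\tau f(y)-(1-\tau)|B'_y|\big)\,dy\le C\delta.$$
The integrand is the sum of the nonnegative functions $h-\tau f-(1-\tau)g$ and $(1-\tau)(g(y)-|B'_y|)$. Taking the concave majorant on $\frac12\Omega$, Proposition~\ref{func} gives
$$\int_{\frac12\Omega}(\widehat g(y)-|B'_y|)\,dy\le Ct^{1-n}\delta.$$
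So the convex set $G=\{(y,u-\rho):y\in\frac12\Omega,\ 0\le u\le\widehat g(y)\}$ has $|G\setminus B'|\le Ct^{1-n}\delta$. Since $\widehat g\ge H/10$ and $|\lambda-1|+|w|\le C\eta$, the set $\lambda G+w$ contains $(B\cup\Ball_{r'})\cap\Gamma$.
\end{proof}

\section{From narrow cones to the whole convex hull}\label{global}
\begin{prop}\label{glue}
Let $X\subset\Ball_{R'}$ be compact, and suppose $|\co((X\cup\Ball_{r'})\cap\Gamma)\setminus X|\le\gamma$ for every circular cone $\Gamma$ of half-angle $\alpha$. Then $|\co(X)\setminus X|\le C\gamma$.
\end{prop}
\begin{proof}
Fix at most $C$ cones $\Gamma_j$ of half-angle $\alpha$ such that every cone of half-angle $\alpha/2$ lies in one of them. Put $X_j=\co((X\cup\Ball_{r'})\cap\Gamma_j)$. Let $X^*$ be the union of the segments $[o,x]$ with $x\in X\cup\Ball_{r'}$. Then $X^*\cap\Gamma_j\subset X_j$, so $|X^*\setminus X|\le C\gamma$.

Let $G(x)=\inf\{a>0:x\in aX^*\}$ be the gauge of $X^*$, and let $G_j$ be the gauge of $X_j$ on $\Gamma_j$. Then $G_j$ is convex and $|x|/R'\le G_j\le G\le|x|/r'$ on $\Gamma_j$. Put $\nu=\sum_j(G-G_j)\mathbf 1_{\Gamma_j}$, which is homogeneous of degree one. In polar coordinates,
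$$\gamma\ge|X_j\setminus X^*|=\frac1n\int_{S^{n-1}\cap\Gamma_j}(G_j^{-n}-G^{-n})\ge c\int_{S^{n-1}\cap\Gamma_j}(G-G_j),$$
so $\int_{S^{n-1}}\nu\le C\gamma$.

Let $P\supset\Ball_{r'/2}$ be a polytope with vertices in $X\cup\Ball_{r'}$, and triangulate $\partial P$ without new vertices. Let $\Sigma$ be one of the resulting $d$-simplices. The function $\phi=(G-1)_+$ vanishes at its vertices. If $x,y\in\Sigma$ and $|x-y|\le c$, then $x,y$ lie in a common $\Gamma_j$. Convexity of $G_j$ then gives, for $z=(1-\theta)x+\theta y$ with $\theta\in[0,1]$,
\begin{equation}\label{short}
\phi(z)\le(1-\theta)\phi(x)+\theta\phi(y)+\nu(z).
\end{equation}

We check the conditions of Lemma~\ref{simplex} on $\Sigma$. Let $N$ be the mean of $\nu$ over $\Sigma$, and let $L=L(n)$ be a large even integer. Let $W_0,W_1$ be homothets in $\Sigma$, where $W_1$ has ratio $a>0$ and $W_0$ either has ratio $a$ or is a vertex. Put $F(\theta)=\Phi((1-\theta)W_0+\theta W_1)$. For $0<i<L$, the homothet at $\theta=i/L$ has ratio at least $a/L$. Averaging \eqref{short} over corresponding points gives
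$$F(\tfrac iL)\le\tfrac12F(\tfrac{i-1}L)+\tfrac12F(\tfrac{i+1}L)+CNa^{-d}.$$
By the discrete maximum principle,
\begin{equation}\label{chord}
F(\theta)\le(1-\theta)F(0)+\theta F(1)+CNa^{-d}
\end{equation}
for $\theta\in\{0,\frac1L,\dots,1\}$. Taking $W_0=\{v\}$, $W_1=\Sigma_{v,a}$ and $\theta=\frac12$ gives (V) with $\lambda=\frac12$. If both ratios equal $a$, one more application of \eqref{short} extends \eqref{chord} to all $\theta\in[0,1]$, and integration gives (T). Lemma~\ref{simplex} yields $\int_\Sigma\phi\le C\int_\Sigma\nu$.

We sum over $\Sigma$. Since $\Ball_{r'/2}\subset P\subset\Ball_{R'}$,
$$|P\setminus X^*|\le C\int_{\partial P}(1-G^{-n})_+\le C\int_{\partial P}\phi\le C\int_{\partial P}\nu\le C\int_{S^{n-1}}\nu\le C\gamma.$$
Hence $|P\setminus X|\le C\gamma$. Such polytopes exhaust $\co(X\cup\Ball_{r'})$ in volume.
\end{proof}

\section{Proof of Theorems~\ref{linear} and~\ref{symdiff}}\label{proofs}
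We now fix $\eta$ and $c_*$ small enough for all of the above, and allow constants to depend on them.

\begin{proof}[Proof of Theorem~\ref{linear}]
Take $c_n=c_*$. If $\delta<c_*t$, both statements follow from Propositions~\ref{cones} and~\ref{glue}. In the remaining case $c_*t\le\delta<t^n$, both $t$ and $\delta$ are at least $c$. Theorem~\ref{HKthm} then gives $|\co(A)|+|\co(B)|\le C\le C\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{symdiff}]
If $\delta\ge c_*t$, use $|A\triangle B|\le2$. Otherwise Proposition~\ref{close} and Theorem~\ref{linear}(1) give a vector $v$ with
$$|A\triangle(B-v)|\le C\big(\sqrt{\delta/t}+|K\setminus A|\big)\le C\sqrt{\delta/t}.\qedhere$$
\end{proof}

\section{Proof that Theorems~\ref{linear} and~\ref{symdiff} imply Theorem~\ref{main}}\label{implication}
We need the following variant of \cite[Theorem 1.7]{FHT}.

\begin{lem}\label{union}
If $X,Y$ are convex bodies with $|X\cap Y|>0$, then $|\co(X\cup Y)|\le|X\cup Y|^n/|X\cap Y|^{n-1}$.
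\end{lem}
\begin{proof}
Put $Z=X\cap Y$ and $W=\co(X\cup Y)$. The support functions satisfy $h_W=\max\{h_X,h_Y\}\le h_X+h_Y-h_Z$. Write $V_1(\cdot)$ for the mixed volume $V(Z,\dots,Z,\cdot)$. By Minkowski's first inequality and the linearity and monotonicity of mixed volumes \cite{Schneider},
$$|Z|^{\frac{n-1}n}|W|^{\frac1n}\le V_1(W)\le V_1(X)+V_1(Y)-|Z|\le|X|+|Y|-|Z|=|X\cup Y|.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We keep $|A|=|B|=1$, but no longer assume compactness. Put $\omega=\sqrt{\delta/t}+t^{1-n}\delta\le2$. It suffices to find $v$ with $|\co(A\cup(B+v))|\le1+C\omega$.

If $\delta\ge ct$ for a small dimensional constant $c$, then $t$ and $\omega$ are bounded below, and Theorem~\ref{HKthm} applies. Otherwise take $v$ from Theorem~\ref{symdiff}, and let $X,Y$ be the closed convex hulls of $A$ and $B+v$. By Theorems~\ref{linear} and~\ref{symdiff},
$$|X\cap Y|\ge1-C\sqrt{\delta/t}\ge\tfrac12\qquad\text{and}\qquad|X\cup Y|\le1+C\omega.$$
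Lemma~\ref{union} gives $|\co(X\cup Y)|\le1+C\omega$.
\end{proof}

\appendix
\section{Sharpness of the bounds}\label{examples}
We use the equal volume formulation, with $\delta=|tA+(1-t)B|/|A|-1$. Let $Q=[0,1]^n$. The first two examples are variants of those in \cite{planar,FHT,HK}.

\textbf{Two boxes.} For $0<h\le3$, take $A=[0,1+h]\times[0,1]^{n-1}$, and obtain $B$ by exchanging the first two coordinates. Then $\delta=t(1-t)h^2/(1+h)$, which takes every value in $(0,t]$. For every $v$,
$$\frac{|A\triangle(B+v)|}{|A|}\ge\frac{2h}{1+h}\ge\sqrt{\delta/t}.$$
This shows that Theorem~\ref{symdiff} is sharp. The larger of two homothetic convex sets $K_A\supset A$ and $K_B\supset B$ contains translates of both $A$ and $B$, so the first term in Theorem~\ref{main} is also necessary.

\textbf{A cube and a point.} Take $A=Q$ and $B=Q\cup\{(1+h)e_n\}$. Then
$$|\co(B)\setminus B|=h/n\qquad\text{and}\qquad\delta=t^{n-1}\min\{(1-t)h,t\}.$$
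Every $\delta\in(0,t^n)$ occurs, with $|\co(B)\setminus B|\ge t^{1-n}\delta/n$. Hence Theorem~\ref{linear}(2) and the second term in Theorem~\ref{main} are sharp. Letting $h\to\infty$ shows that neither theorem extends to $\delta=t^n$. Exchanging $A$ and $B$ gives $\delta=(1-t)^{n-1}th$ for $h\le1$, so the bound in Theorem~\ref{linear}(1) is sharp.

\textbf{A cube and the vertices of a larger cube.} Take $A=Q\cup\{0,h\}^n$ and $B=Q$, with $1\le h\le1/t$. Then $|\co(A)|=h^n$, while $\delta\le(1+th)^n-1\le2^nth$. Since $n\ge2$, the bound in Theorem~\ref{linear}(1) fails for large $h$. So its range cannot be extended to $\delta<a(t)\,t$ with $a(t)\to\infty$ as $t\to0$.

\end{document}
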